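\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dh}{\widehat D}
\newcommand{\UGWT}{\operatorname{UGWT}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tips}{\operatorname{tips}}
\newcommand{\eqd}{\stackrel{d}{=}}

\begin{document}

\title{The number of long cycles in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exponential growth rate of the number of cycles of a given linear length in a large random graph with prescribed degrees. It is given by the cavity formula conjectured by Marinari and Semerjian [\emph{J. Stat. Mech.} (2006) P06019]. The result covers the Erd\H{o}s--R\'enyi graph of any mean degree $c>1$. The proof adapts the scheme by which Anantharam and Salez treated the densest subgraph problem: the model is relaxed so that it becomes local, and the relaxation is removed on the limiting tree by means of unimodularity.
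\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple graph on $n$ vertices, and let $N_L(G)$ be its number of cycles of length $L$. When $L$ is bounded, $N_L(G)$ is a sum of local quantities. When $L$ is proportional to $n$ it is not: deciding whether $N_n(G)>0$ is already the Hamilton cycle problem. In this second regime a sparse graph may contain exponentially many cycles, and the quantity of interest is the \emph{entropy} $\frac1n\log N_L(G)$.

For random $d$-regular graphs with $d\ge3$, the entropy is known from the work of Robinson and Wormald \cite{RW} on Hamilton cycles and its extension by Garmo \cite{Ga}. If $L/n\to\lambda\in(0,1)$, it converges in probability to
\begin{equation}\label{eq:regular}
-(1-\lambda)\log(1-\lambda)+\Big(\frac d2-\lambda\Big)\log\Big(1-\frac{2\lambda}{d}\Big)+\lambda\log(d-1).
\end{equation}
The proofs compare $N_L$ with its expectation. When the degrees fluctuate, the expectation can still be computed \cite{BM}, but it is believed to be dominated by atypical graphs and to have the wrong exponential order \cite{MS}.

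Marinari and Semerjian \cite{MS}, see also \cite{MMS}, studied random graphs $\mathbb G_n$ with an arbitrary light-tailed degree distribution by the nonrigorous cavity method. They conjectured that there are a threshold $\ell_*$ and a positive function $\sigma$ such that, whenever $L_n/n\to\lambda$,
\[
\frac1n\log N_{L_n}(\mathbb G_n)\xrightarrow[n\to\infty]{\PP}\sigma(\lambda)\qquad\text{if }0<\lambda<\ell_*,
\]
while $N_{L_n}(\mathbb G_n)=0$ with high probability if $\lambda>\ell_*$. They also expressed $\sigma$ through a distributional fixed-point equation, which is stated in Section~\ref{sec:results}. To our knowledge, even the existence of the limit was open for the Erd\H{o}s--R\'enyi graph, for every mean degree $c>1$. We prove the conjecture, with the predicted formula, for all supercritical degree distributions of finite variance.

\section{Local weak convergence}

We recall the few notions that are needed. See \cite{BS,AS04,AL} for the general theory.

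\subsection*{Local limits}
A sequence of finite graphs $G_n$ has \emph{local weak limit} $\mu$ if, for every $r$, the ball of radius $r$ around a uniform vertex of $G_n$ converges in law to the ball of radius $r$ around the root of a random rooted graph with law $\mu$. We always index so that $G_n$ has $n$ vertices.

\subsection*{Galton--Watson trees}
Let $\pi$ be a law on $\{0,1,\dots\}$ with finite, positive mean. Throughout, $D$ has law $\pi$, and $\Dh$ has the law $\PP(\Dh=k)=(k+1)\pi_{k+1}/\E[D]$. We write $\UGWT(\pi)$ for the law of the tree whose root has $D$ children and whose other vertices have independent numbers of children distributed as $\Dh$. We set
\[
m:=\E[\Dh],\qquad g(t):=\E[t^{\Dh}].
\]
If $m>1$, then $\pi_d>0$ for some $d\geq3$. Moreover $g$ has exactly one fixed point $q$ in $[0,1)$, and $g'(q)<1$.

\subsection*{Unimodularity}
We use the mass transport principle for $\UGWT(\pi)$ in the following concrete form. Let $R$ be a symmetric function of finitely many arguments. Let $z,z^*,z_1,z_2,\dots$ be i.i.d., independent of $D$ and $\Dh$, and suppose that $z\eqd R(z_1,\dots,z_{\Dh})$. Think of $z_1,\dots,z_D$ as messages received by the root, and of
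\[
z_i^*:=R\big((z_k)_{k\le D,\,k\ne i}\big)
\]
as its replies. By size-biasing, for any $F$ such that $F(z,z^*)$ is integrable,
\begin{equation}\label{eq:mtp}
\E\Big[\sum_{i=1}^DF(z_i,z_i^*)\Big]=\E[D]\,\E[F(z,z^*)]=\E\Big[\sum_{i=1}^DF(z_i^*,z_i)\Big].
\end{equation}
The messages may be vector-valued.

\subsection*{Prescribed degrees}
Consider degree sequences $\mathbf d_n=(d_n(i))_{i\le n}$ with even sums, such that
\begin{equation}\label{eq:hyp}
\frac1n\sum_{i=1}^n\one_{\{d_n(i)=k\}}\to\pi_k\quad\text{for all }k,
\qquad
\sup_n\frac1n\sum_{i=1}^nd_n(i)^2<\infty .
\end{equation}
The \emph{pairing model} gives $d_n(i)$ half-edges to vertex $i$ and matches all half-edges uniformly. The resulting multigraph converges locally in probability to $\UGWT(\pi)$ \cite[Chapter~4]{Ho}. It is simple with probability bounded away from $0$ \cite{Ja}, and given that it is simple, it is uniform among the simple graphs with degrees $\mathbf d_n$. Hence whatever holds with high probability (w.h.p.) in the pairing model also holds w.h.p.\ for the uniform graph.

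\section{Results}\label{sec:results}

Fix $\pi$ with $1<m<\infty$. For a finite list $\mathbf z$ of nonnegative numbers, set
\[
e_1(\mathbf z):=\sum_kz_k,\qquad e_2(\mathbf z):=\sum_{k<l}z_kz_l,\qquad \rho(\mathbf z):=\frac{e_1(\mathbf z)}{1+e_2(\mathbf z)}.
\]
Given an \emph{activity} $u>0$, the cavity equation for a law $Q$ on $[0,\infty)$ reads
\begin{equation}\label{eq:rde}
z\eqd u\,\rho(z_1,\dots,z_{\Dh}),
\end{equation}
where $z,z^*,z_1,z_2,\dots$ are i.i.d.\ with law $Q$. (The variable used in \cite{MS} is $z/u$.) To a solution we attach the two numbers
\begin{align}
\varphi&:=\E\big[\log(1+e_2(z_1,\dots,z_D))\big]-\frac{\E[D]}2\,\E\Big[\log\Big(1+\frac{zz^*}u\Big)\Big],\label{eq:phi}\\
\ell&:=\frac{\E[D]}2\,\E\Big[\frac{zz^*}{u+zz^*}\Big].\label{eq:ell}
\end{align}
The point mass $\delta_0$ is always a solution. Our first result shows that there is at most one other, so that the cavity prediction is unambiguous.

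\begin{theorem}\label{th:1}
Assume that $1<m<\infty$.

\emph{Existence and uniqueness.} Equation \eqref{eq:rde} has a solution other than $\delta_0$ if and only if $um>1$, and this solution is unique. Call it $Q_u$, and set $Q_u:=\delta_0$ if $um\le1$.

\emph{Regularity.} Let $\varphi(u)$ and $\ell(u)$ be the values of \eqref{eq:phi} and \eqref{eq:ell} at $Q_u$. Then $\ell$ is continuous, at most $1$, and strictly increasing on $[1/m,\infty)$. Moreover
\[
\varphi(u)=\int_0^u\ell(v)\,\frac{dv}v .
\]
\end{theorem}

We may therefore define
\[
\ell_*:=\lim_{u\to\infty}\ell(u),\qquad
\sigma(\lambda):=\inf_{u>0}\{\varphi(u)-\lambda\log u\}.
\]
By Theorem~\ref{th:1}, $\ell$ is a homeomorphism from $(1/m,\infty)$ onto $(0,\ell_*)$. On the latter interval $\sigma$ is continuous and strictly concave, and
\[
\sigma(\ell(u))=\varphi(u)-\ell(u)\log u .
\]
This is the formula proposed in \cite{MS}. Our second result says that it is an upper bound for every graph sequence with the right local limit.

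\begin{theorem}\label{th:2}
Let $G_n$ be simple graphs with local weak limit $\UGWT(\pi)$, where $1<m<\infty$, and with average degree tending to $\E[D]$. Then for every $u>0$,
\[
\limsup_{n\to\infty}\frac1n\log\sum_LN_L(G_n)\,u^L\le\varphi(u).
\]
\end{theorem}

Our main result is that random graphs attain this bound, at each individual length.

\begin{theorem}\label{th:3}
Assume \eqref{eq:hyp} and $m>1$. Let $\mathbb G_n$ be uniform among the simple graphs with degrees $\mathbf d_n$. If $L_n/n\to\lambda\in(0,\ell_*)$, then
\[
\frac1n\log N_{L_n}(\mathbb G_n)\xrightarrow[n\to\infty]{\PP}\sigma(\lambda)>0 .
\]
If $\lambda>\ell_*$, then w.h.p.\ no cycle of $\mathbb G_n$ has length at least $\lambda n$.
\end{theorem}

Conditioning on the degrees shows that Theorem~\ref{th:3} applies to $G(n,c/n)$ for every $c>1$. There $D$ and $\Dh$ are both Poisson with mean $c$. For $d$-regular graphs, $Q_u$ is the point mass at the positive root of $\binom{d-1}2z^2=u(d-1)-1$, and one recovers \eqref{eq:regular}. We make no claim at $\lambda=\ell_*$, where the answer depends on the sequence $L_n$.

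Taking $u=1$ in Theorems~\ref{th:2} and~\ref{th:3} shows that w.h.p.\ $\mathbb G_n$ has $e^{\varphi(1)n+o(n)}$ cycles in total, and that almost all of them have length $\ell(1)n+o(n)$. The proof of Theorem~\ref{th:2} applies as well to paths and to disjoint unions of cycles. These therefore have the same entropy $\sigma$.

\section{Proof ingredients and related work}

\subsection*{The scheme}
We follow the objective method \cite{AS04}, in the form given to it by Anantharam and Salez \cite{AnS}. Their problem, load balancing, has long-range dependence. They perturb it by a parameter $\eps$ which makes it contracting, hence local, and then use convexity and unimodularity to let $\eps\to0$ on the limiting object. We do the same for a counting problem.

\subsection*{Relaxation}
The number of long cycles is not local: a disjoint union of small regular graphs of large girth looks like a random regular graph, yet has no long cycle. We therefore count all subgraphs of maximum degree $2$, giving a weight $\eps$ to each vertex of degree $1$ (Section~\ref{sec:relax}). The associated recursion is a strict contraction, because of an elementary inequality (Section~\ref{sec:local}). This parallels the decay of correlations for matchings \cite{BGKNT}. Bounds on influences of a similar kind appear in the theory of sector-stable polynomials \cite{AASV}.

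Salez \cite{Sa} proved the cavity formula for a class of degree constraints under which the edges at a vertex are negatively correlated. The constraint ``degree $0$ or $2$'' is not in this class, and $\rho$ is not monotone. When degrees are at most $3$ and $u<1$, disjoint unions of cycles form the high-temperature expansion of the ferromagnetic Ising model, whose free energy was found by Dembo and Montanari \cite{DM}. Neither work counts single cycles.

\subsection*{Removing the relaxation}
A solution of \eqref{eq:rde} can be read as an \emph{allocation}, which splits the amount $\log u$ carried by each edge between its two end-points. Each vertex responds monotonically to the shares it receives. This expresses the concavity of the Bethe entropy, a property discovered for perfect matchings by Vontobel \cite{Vo}. As in \cite{AnS}, monotonicity and unimodularity together give uniqueness (Section~\ref{sec:unique}). A second mass transport prevents the messages from escaping to infinity as $\eps\to0$ (Section~\ref{sec:limit}).

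\subsection*{From many paths to one cycle}
It remains to turn a family of long paths into a single cycle of prescribed length, at negligible cost in entropy (Section~\ref{sec:th3}). We use sprinkling and the depth-first search lemma of \cite{BKS}. Lengths are adjusted by chords, an idea used by Alon, Krivelevich and Lubetzky \cite{AKL}. With prescribed degrees one cannot add edges at will. Instead we hide a few vertices inside the edges of a smaller pairing model and reinsert them afterwards.

The existence of long cycles, as opposed to their number, has a large literature starting with \cite{AKS}. Theorem~\ref{th:3} forces $\ell_*$ to agree with the scaling limit of the longest cycle, found for $G(n,c/n)$ with large $c$ in \cite{AF,An}. Our subject here is the function $\sigma$.

\section{Two inequalities at a vertex}\label{sec:local}

Given $\mathbf z\in[0,\infty)^r$, define a law on the subsets $S\subseteq\{1,\dots,r\}$ with $|S|\in\{0,2\}$ by
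\[
p_{\mathbf z}(S):=\frac{\prod_{k\in S}z_k}{1+e_2(\mathbf z)} .
\]
Write $\mathbf z_{\setminus k}$ for the list with $z_k$ removed. The marginals $x_k:=p_{\mathbf z}(k\in S)$ satisfy
\begin{equation}\label{eq:odds}
\frac{x_k}{1-x_k}=z_k\,\rho(\mathbf z_{\setminus k}),\qquad \sum_kx_k\le2 .
\end{equation}

\begin{lemma}[Nonexpansion]\label{lm:nonexp}
For $\mathbf z\in(0,\infty)^r$, let $a_k:=\partial\log\rho/\partial\log z_k$. Then $\sum_k|a_k|<1$ if $r\ge2$, and for all $r\geq1$,
\[
\sum_{k\ge2}|a_k|\le1-\frac{z_1}{e_1(1+e_2)} .
\]
\end{lemma}

\begin{proof}
Set $c_k:=e_1(e_1-z_k)-e_2=e_1(\mathbf z_{\setminus k})^2-e_2(\mathbf z_{\setminus k})$. This is nonnegative, and positive if $r\ge2$. We have
\[
a_k=\frac{z_k}{e_1}-\frac{z_k(e_1-z_k)}{1+e_2}=\frac{z_k(1-c_k)}{e_1(1+e_2)} .
\]
Since $\sum_kz_k(e_1-z_k)=2e_2$, we also have $\sum_kz_k(1+c_k)=e_1(1+e_2)$. Both claims follow from $|1-c_k|\le1+c_k$, which is strict when $c_k>0$.
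\end{proof}

For $r\ge2$ and $\mathbf z\in(0,\infty)^r$, define the \emph{shares}
\[
\theta_k:=\frac12\log\frac{z_k}{\rho(\mathbf z_{\setminus k})} .
\]

\begin{lemma}[Monotonicity]\label{lm:mono}
Let $r\ge2$, and let $\mathbf z,\mathbf z'\in(0,\infty)^r$ have marginals $x,x'$ and shares $\theta,\theta'$. Then
\[
\sum_{k}(x_k-x_k')(\theta_k-\theta_k')\ge0 .
\]
If $r\ge3$, equality holds only when $\mathbf z=\mathbf z'$.
\end{lemma}

\begin{proof}
If $r=2$, then $x_1=x_2$ and $\theta_1=-\theta_2$, so the sum vanishes. Let $r\ge3$, and use the coordinates $y_k=\log z_k$. Let $A$ be the matrix with entries $\partial\log\rho(\mathbf z_{\setminus k})/\partial y_l$, and let $V$ be the diagonal matrix with entries $x_k(1-x_k)$. By \eqref{eq:odds}, the Jacobians of $x$ and $\theta$ are $V(I+A)$ and $\frac12(I-A)$.

The first Jacobian is the covariance matrix of the indicators $\one_{\{k\in S\}}$, so it is symmetric. Thus $A$ is self-adjoint for the inner product $\langle v,w\rangle_V:=v^{\top}Vw$. By Lemma~\ref{lm:nonexp} its spectral radius is less than $1$. In particular the covariance is positive definite, so $(p_{\mathbf z})$ is a minimal exponential family. For such a family, $y\mapsto x$ is a diffeomorphism onto the interior of the convex hull of the support \cite[Section~3.5]{WJ}.

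Suppose that $\mathbf z\ne\mathbf z'$, and move $y$ so that $x$ runs through the segment from $x'$ to $x$ at constant velocity. Along this path,
\[
\dot x^{\top}\dot\theta=\tfrac12\big\langle(I+A)\dot y,(I-A)\dot y\big\rangle_V=\tfrac12\big(\|\dot y\|_V^2-\|A\dot y\|_V^2\big)>0 .
\]
Integration gives the claim.
\end{proof}

\section{The $\eps$-relaxed model}\label{sec:relax}

For $u>0$, $0<\eps\le1$ and a finite graph $G=(V,E)$, set
\[
Z_G(u,\eps):=\sum_Hu^{|H|}\eps^{\tips(H)} .
\]
The sum is over all $H\subseteq E$ of maximum degree at most $2$, and $\tips(H)$ is the number of vertices of degree $1$ in $H$. We let $\PP_{u,\eps}$ be the corresponding probability measure on subgraphs. Note that
\begin{equation}\label{eq:trivial}
1\le Z_G(u,\eps)\le(1+u)^{|E|}.
\end{equation}

The relaxation amounts to giving every vertex one extra message $z_0=\eps$: a vertex of degree $1$ in $H$ is one whose pair $S$ contains the index $0$. The relaxed cavity equation is accordingly
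\begin{equation}\label{eq:rdeeps}
z\eqd u\,\rho(\eps,z_1,\dots,z_{\Dh}).
\end{equation}
Consider a solution, allowing also $\eps=0$. Put $p:=p_{(\eps,z_1,\dots,z_D)}$ and $x:=zz^*/(u+zz^*)$. By \eqref{eq:odds}, the marginal of $p$ at an index $i\ge1$ is $x_i=z_iz_i^*/(u+z_iz_i^*)$. We define $\varphi$ by \eqref{eq:phi} with $e_2(\eps,z_1,\dots,z_D)$ in the first term, $\ell$ by \eqref{eq:ell}, and
\[
\tau:=\E[p(0\in S)],\qquad s:=\E[\Ent(p)]-\frac{\E[D]}2\,\E[\Ent(x)] .
\]
Here $\Ent$ is Shannon entropy, and $x$ is identified with a Bernoulli law. By \eqref{eq:mtp}, $\ell=\frac12\E[\sum_{i\geq1}x_i]\le1$.

\begin{lemma}\label{lm:entropy}
If $\E[|\log z|;z>0]<\infty$, then $\varphi=s+\ell\log u+\tau\log\eps$. The last term is $0$ when $\eps=0$.
\end{lemma}

\begin{proof}
With the convention $0\log0=0$,
\begin{align*}
\Ent(p)&=\log(1+e_2(\eps,z_1,\dots,z_D))-\sum_{i=1}^Dx_i\log z_i-p(0\in S)\log\eps,\\
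\Ent(x)&=\log(1+zz^*/u)-x\log(zz^*)+x\log u .
\end{align*}
All terms are integrable, and \eqref{eq:mtp} gives $\E[\sum_ix_i\log z_i]=\frac12\E[D]\,\E[x\log(zz^*)]$.
\end{proof}

\begin{proposition}[Locality of the relaxed model]\label{pr:local}
Let $\pi$ have finite support and positive mean. For $u>0$ and $0<\eps\le1$, equation \eqref{eq:rdeeps} has a solution $Q_{\pi,u,\eps}$ supported on a compact subset of $(0,\infty)$, whose parameters $\varphi(\pi,u,\eps)$, $\ell(\pi,u,\eps)$, $\tau(\pi,u,\eps)$ have the following properties.
\begin{enumerate}
\item[(i)] If $G_n$ has bounded degrees and local weak limit $\UGWT(\pi)$, then
\[
\tfrac1n\log Z_{G_n}(u,\eps)\to\varphi(\pi,u,\eps).
\]
Under $\PP_{u,\eps}$, the ratio $|H|/n$ tends to $\ell(\pi,u,\eps)$ in probability.
\item[(ii)] The function $\varphi(\pi,\cdot,\cdot)$ is convex in $(\log u,\log\eps)$, with partial derivatives $\ell$ and $\tau$.
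\end{enumerate}
\end{proposition}

\begin{proof}
On a finite or infinite graph with degrees at most $\Delta$, consider the system
\begin{equation}\label{eq:bp}
z(i\to j)=u\,\rho\big(\eps,(z(k\to i))_{k\sim i,\,k\ne j}\big).
\end{equation}
We always have $\rho(\eps,\mathbf z)\le(\eps+e_1(\mathbf z))/(1+\eps e_1(\mathbf z))\le1/\eps$. Set $B:=1+\Delta u/\eps$. If the inputs lie in $[0,u/\eps]$, then the output lies in
\[
K:=\big[u\eps/(1+B^2),\,u/\eps\big].
\]
On $K$, Lemma~\ref{lm:nonexp} shows that the right-hand side of \eqref{eq:bp} is a contraction for the supremum norm of the logarithms, with ratio $1-\kappa$, where $\kappa:=\eps/(B(1+B^2))$.

Hence \eqref{eq:bp} has a unique solution. It is continuous in $(u,\eps)$, and each message is determined, up to an error $O((1-\kappa)^r)$, by the ball of radius $r$ around its edge. On a Galton--Watson tree with offspring $\Dh$, the message that the root sends to an added parent solves \eqref{eq:rdeeps}. We let $Q_{\pi,u,\eps}$ be its law.

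Now let $G$ be finite. For an edge $e=\{i,j\}$, put $w_e:=z(i\to j)z(j\to i)/u$ and $x_e:=w_e/(1+w_e)$. Define
\[
F_G(u,\eps):=\sum_{o\in V}\log\Big(1+e_2\big(\eps,(z(i\to o))_{i\sim o}\big)\Big)-\sum_{e\in E}\log(1+w_e).
\]
By \eqref{eq:odds}, this expression is stationary with respect to each message. The messages are smooth in $(u,\eps)$ by the implicit function theorem. Therefore
\[
\frac{\partial F_G}{\partial\log u}=\sum_ex_e,\qquad \frac{\partial F_G}{\partial\log\eps}=\sum_op_o(0\in S),
\]
where $p_o$ is the law attached to the messages entering $o$. Along $G_n$, the function $F_{G_n}/n$ and these two derivatives converge boundedly on compact sets to $\varphi$, $\ell$ and $\tau$. So $\ell$ and $\tau$ are the partial derivatives of $\varphi$.

Next we compare $F_G$ with $\log Z_G$. Suppose that the ball of radius $r$ around $e$ is a tree, and condition $H$ on all edges outside this ball. The conditional probability that $e\in H$ is computed exactly by the recursion \eqref{eq:bp} on the ball. A boundary vertex sends $u\eps$, $u/\eps$ or $0$, according to whether it has $0$, $1$ or $2$ outside edges in $H$. One step later all messages are in $K$. Hence
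\[
\PP_{u,\eps}(e\in H)=x_e+O((1-\kappa)^r).
\]
Both $\PP_{u,\eps}(e\in H)$ and $x_e$ are at most $u/\eps^2$, and both $\log Z_G$ and $F_G$ tend to $0$ as $u\to0$. Thus
\[
\log Z_G(u,\eps)-F_G(u,\eps)=\int_0^u\sum_e\big(\PP_{v,\eps}(e\in H)-x_e(v)\big)\frac{dv}v ,
\]
and along $G_n$ this is $o(n)$ by dominated convergence. This proves the first part of (i). The second part follows from Chernoff's bound, since the limit is differentiable in $\log u$. Finally, $\varphi$ is convex as a limit of convex functions, suitable graphs $G_n$ being supplied by the pairing model.
\end{proof}

\section{Uniqueness at $\eps=0$}\label{sec:unique}

In this section and the next, $1<m<\infty$. A solution $Q$ of \eqref{eq:rde} is \emph{nontrivial} if $Q\ne\delta_0$. Since $\rho(\mathbf z)=0$ only when all entries vanish, $Q(\{0\})$ is a fixed point of $g$. So every nontrivial solution has $Q(\{0\})=q$.

\begin{lemma}\label{lm:int}
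If \eqref{eq:rde} has a nontrivial solution, then $\E[|\log z|;z>0]<\infty$ and $um>1$.
\end{lemma}

\begin{proof}
Given that it is positive, $z$ solves the same equation with $\Dh$ replaced by the number $N$ of positive inputs, conditioned on $N\ge1$. We have $\E[N]<\infty$ and $\PP(N=1)=g'(q)<1$. Write $X_k:=|\log z_k|$ for the positive inputs, and $X$ for the same function of the output.

If $N=1$, then $\rho=z_1$. If $N\ge2$ and $z_{(1)}\ge z_{(2)}$ are the two largest inputs, then $\rho$ is within a factor $N^2$ of $z_{(1)}\wedge z_{(2)}^{-1}$. The logarithm of the latter has absolute value $|\log z_{(1)}|\wedge|\log z_{(2)}|$. In both cases, for all $a,M>0$,
\[
X\wedge M\le|\log u|+2\log N+a+\sum_{k=1}^N(X_k\wedge M)\,\one\Big\{N=1\text{ or }\max_{l\ne k}X_l>a\Big\}.
\]
Given $N$, the $k$th indicator is independent of $X_k$. The expected sum of the indicators tends to $g'(q)<1$ as $a\to\infty$. For large $a$ we thus get a bound on $\E[X\wedge M]$ that does not depend on $M$. This proves the first claim.

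The second claim is clear if $u>1$, so let $u\le1$. Return to the unconditioned equation, and put $r_k:=\sum_{l\ne k}z_l$. Since $1+e_2\ge1+z_kr_k$, we have $\rho\le\sum_k(z_k\wedge r_k^{-1})$. Hence
\[
\E[z\wedge M]\le am+\E\Big[\sum_{k=1}^{\Dh}\one_{\{r_k<1/a\}}\Big]\,\E[z\wedge M].
\]
Again the coefficient tends to $g'(q)$ as $a\to\infty$, so $\E[z]<\infty$. Finally $\rho\le e_1$, with strict inequality on an event of positive probability. Therefore $0<\E[z]<um\,\E[z]$.
\end{proof}

\begin{proposition}[Uniqueness and monotonicity]\label{pr:unique}
Let $Q,Q'$ be nontrivial solutions of \eqref{eq:rde} at activities $u,u'$, with parameters $\ell,\ell'$. Then
\[
(\log u-\log u')(\ell-\ell')\ge0,
\]
and equality forces $u=u'$ and $Q=Q'$.
\end{proposition}

\begin{proof}
Apply the two recursions simultaneously to i.i.d.\ pairs $(z_k,z_k')$, with the same $\Dh$. This defines a weakly continuous map from the compact convex set of couplings of $Q$ and $Q'$ to itself. By the Schauder--Tychonoff theorem it has a fixed point, which we take as the law of $(z,z')$. The probability that $z=z'=0$ is a fixed point of $g$ smaller than $1$, so it equals $q$. Thus $z$ and $z'$ vanish together almost surely.

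Consider two such pairs, $(z,z')$ and $(z^*,z'^*)$. If all four numbers are positive, set
\[
F:=(x-x')(\theta-\theta'),\qquad x:=\frac{zz^*}{u+zz^*},\qquad\theta:=\frac12\log\frac{uz}{z^*},
\]
with $x',\theta'$ defined likewise from $u',z',z'^*$. Otherwise $x=x'=0$, and we set $F:=0$. By Lemma~\ref{lm:int}, $F$ is integrable.

The shares of the two ends of an edge add up to $\log u$. So $F$ and its reversal add up to $(x-x')(\log u-\log u')$. Writing $F_i$ for the value of $F$ on the $i$th edge at the root, \eqref{eq:mtp} gives
\[
\E\Big[\sum_{i=1}^DF_i\Big]=(\log u-\log u')(\ell-\ell').
\]
If fewer than two of the $z_i$ are positive, then all $F_i$ vanish. Otherwise $\sum_iF_i$ is the sum in Lemma~\ref{lm:mono}, applied to the positive entries. This proves the inequality.

If equality holds, then almost surely $z_i=z_i'$ for all $i$ whenever at least three of the $z_i$ are positive. As $\PP(D\ge3)>0$ and the pairs are i.i.d., this forces $z=z'$ almost surely. Hence $Q=Q'$, and the recursion then gives $u=u'$.
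\end{proof}

\section{The $\eps\to0$ limit}\label{sec:limit}

We call $(\pi^k,\eps_k)$ an \emph{approximating sequence} if each $\pi^k$ has finite support, $\pi^k\to\pi$ weakly with convergence of the means, and $0<\eps_k\to0$. The size-biased laws then converge as well.

\begin{proposition}[Stability]\label{pr:stab}
Let $(\pi^k,\eps_k)$ be an approximating sequence, and let $u_k\to u>0$. Then $Q^k:=Q_{\pi^k,u_k,\eps_k}$ converges weakly to a solution of \eqref{eq:rde}. This solution is nontrivial if and only if $um>1$. The parameters $\ell$ and $s$ converge to those of the limit.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $Q^k$ converges to a law $Q$ on $[0,\infty]$. We drop the index $k$ from $D$, $u$, $\eps$ and the messages.

\emph{Step 1: no mass at infinity.} Choose $A=A_k\to\infty$ slowly enough that
\[
Q^k([A,A^3])\to0,\qquad \liminf_kQ^k((A^3,\infty))\ge Q(\{\infty\}).
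\]
Call a message \emph{large} if it exceeds $A^3$. With probability $1-o(1)$, we have $D\le\sqrt A$ and each of $z_1,\dots,z_D$ is either large or less than $A$. Define
\[
\mathrm{In}:=\sum_{i=1}^Dx_i\,\one\{z_i\text{ large},\ z_i^*\text{ not large}\},\qquad
\mathrm{Out}:=\sum_{i=1}^Dx_i\,\one\{z_i^*\text{ large},\ z_i\text{ not large}\}.
\]
Both lie in $[0,2]$, and they have the same mean by \eqref{eq:mtp}.

Work on the event above, with $k$ large. The reply $z_i^*$ is not large if none of the other inputs is large, because $\rho\le e_1$. Nor is it large if at least two of the other inputs are large, because then $\rho\le e_1/e_2\le(D+1)A^{-3}$. Let $I$ be the number of large inputs.
\begin{itemize}
\item If $I=0$ or $I=2$, then $\mathrm{Out}=0$.
\item If $I=1$, say with $z_1$ large, then $\mathrm{In}=x_1$ and
\[
\mathrm{Out}\le\sum_{i\ge2}x_i\le x_1+2\,p(S\ne\varnothing,\ 1\notin S).
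\]
In a nonempty $S$ that avoids $1$, replacing a nonzero index by $1$ multiplies the weight by at least $A^2$. So the last probability is at most $(D+1)^2A^{-2}=o(1)$.
\item If $I\ge3$, then no reply is large and $\mathrm{Out}=0$. A set $S$ without a large index has weight at most $A^2$, while $e_2\ge A^6$. Hence $\mathrm{In}\ge1-o(1)$.
\end{itemize}
Taking expectations gives $\PP(I\ge3)\to0$. Since $\pi$ charges a degree at least $3$, it follows that $Q(\{\infty\})=0$.

By continuity of $\rho$, the law $Q$ solves \eqref{eq:rde}. The parameters $\ell$ and $s$ are expectations of continuous functions of $(D,z_1,\dots,z_D)$ that are $O(D)$. They converge because the degrees are uniformly integrable.

\emph{Step 2: no collapse when $um>1$.} Suppose that $um>1$ and $Q=\delta_0$. Fix $0<\eta<1/2$. Consider inputs $z_1,\dots,z_{\Dh}$, and put $r_i:=\eps+\sum_{l\ne i}z_l$. We claim that
\[
1\wedge u\rho(\eps,z_1,\dots,z_{\Dh})\ge\frac{u\wedge1}{1+2\eta}\sum_{i=1}^{\Dh}(z_i\wedge1)\,\one_{\{r_i\le\eta\}} .
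\]
If exactly one index $i$ has $r_i\le\eta$, then $\rho\ge z_i/(1+\eta z_i+\eta^2)\ge(z_i\wedge1)/(1+2\eta)$. If two or more do, then $e_1\le2\eta$ and $e_2\le2\eta^2$, so $\rho\ge e_1/(1+2\eta)$. The claim follows in both cases.

Take expectations and divide by $\E[z\wedge1]>0$. We obtain
\[
1\ge\frac{u\wedge1}{1+2\eta}\,\E\Big[\sum_{i=1}^{\Dh}\one_{\{r_i\le\eta\}}\Big].
\]
Since $Q=\delta_0$, the last expectation has lower limit at least $m$, by Fatou's lemma. Letting $\eta\to0$ gives $(u\wedge1)m\le1$, a contradiction.

Thus $Q$ is nontrivial if $um>1$. By Lemma~\ref{lm:int} it is trivial otherwise. By Proposition~\ref{pr:unique} it does not depend on the subsequence.
\end{proof}

\begin{proposition}[Convergence of the free energy]\label{pr:free}
For every approximating sequence and every $u>0$,
\[
\varphi(\pi^k,u,\eps_k)\to\int_0^u\ell(v)\,\frac{dv}v=\varphi(u).
\]
\end{proposition}

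\begin{proof}
Let $\Phi(u)$ denote the integral. For $0<v_0<u$, Proposition~\ref{pr:local} gives
\[
\varphi(\pi^k,u,\eps_k)=\varphi(\pi^k,v_0,\eps_k)+\int_{v_0}^u\ell(\pi^k,v,\eps_k)\,\frac{dv}v .
\]
The first term is $O(v_0)$ uniformly in $k$, by \eqref{eq:trivial}. The second converges by Proposition~\ref{pr:stab} and bounded convergence. Letting $v_0\to0$ shows that $\varphi(\pi^k,u,\eps_k)\to\Phi(u)$.

The same holds for the approximating sequence $(\pi^k,\sqrt{\eps_k})$. By convexity in $\log\eps$,
\[
0\le\tfrac12\,\tau(\pi^k,u,\eps_k)\log(1/\eps_k)\le\varphi(\pi^k,u,\sqrt{\eps_k})-\varphi(\pi^k,u,\eps_k)\to0 .
\]
We may now pass to the limit in Lemma~\ref{lm:entropy}. This gives $\Phi(u)=s+\ell(u)\log u$, where $s$ is the parameter of $Q_u$. By Lemmas~\ref{lm:int} and~\ref{lm:entropy}, the right-hand side equals $\varphi(u)$.
\end{proof}

\section{Proof of Theorems~\ref{th:1} and~\ref{th:2}}

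\begin{proof}[Proof of Theorem~\ref{th:1}]
Existence follows from Proposition~\ref{pr:stab}, and the necessity of $um>1$ from Lemma~\ref{lm:int}. Uniqueness and strict monotonicity follow from Proposition~\ref{pr:unique}. The integral formula is in Proposition~\ref{pr:free}.

To prove continuity, let $u_k\to u$. By Proposition~\ref{pr:stab} applied at each $u_k$, we can choose an approximating sequence with $|\ell(\pi^k,u_k,\eps_k)-\ell(u_k)|\le1/k$. The same proposition gives $\ell(\pi^k,u_k,\eps_k)\to\ell(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Let $G_n^\Delta$ be obtained by deleting all edges at vertices of degree greater than $\Delta$. Its local weak limit is $\UGWT(\pi^\Delta)$, where $\pi^\Delta$ is the law of $\one_{\{D\le\Delta\}}\mathrm{Bin}(D,\PP(\Dh<\Delta))$. The number $t$ of deleted edges is at most $(\omega_\Delta+o(1))n$, where $\omega_\Delta:=\E[D;D>\Delta]$.

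A cycle of length $L$ in $G_n$ leaves in $G_n^\Delta$ a subgraph with between $L-t$ and $L$ edges and at most $2t$ tips. At most $2^t$ cycles leave the same subgraph. Hence
\[
\sum_LN_L(G_n)\,u^L\le\big(2(u\vee u^{-1})\,\eps^{-2}\big)^t\,Z_{G_n^\Delta}(u,\eps).
\]
Take $\eps=\eps_\Delta:=\omega_\Delta+1/\Delta$. Then $(\pi^\Delta,\eps_\Delta)$ is an approximating sequence, and $\omega_\Delta\log\eps_\Delta\to0$. Let $n\to\infty$ using Proposition~\ref{pr:local}, and then $\Delta\to\infty$ using Proposition~\ref{pr:free}.
\end{proof}

\section{Proof of Theorem~\ref{th:3}}\label{sec:th3}

We begin with two lemmas on uniform pairings. The first joins many blocks into a path, and the second closes a path into a cycle of prescribed length.

\begin{lemma}\label{lm:merge}
Let at most $Cn$ half-edges be paired uniformly. Among them, consider $N$ disjoint blocks, each made of $k$ entries and $k$ exits. Suppose that $\gamma^2Nk^2\ge4Cn$. Then, with probability at least $1-(4e^{-2})^N$, there is a sequence of at least $(1-2\gamma)N$ distinct blocks in which each block has an exit paired with an entry of the next.
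\end{lemma}

\begin{proof}
Fix disjoint sets $X,Y$ of $\lceil\gamma N\rceil$ blocks each, and reveal the partners of the exits of $X$ one at a time. There are at least $\gamma Nk/2$ steps. Until an entry of $Y$ is hit, each step hits one with probability at least $\gamma Nk/(Cn)$. So all steps miss with probability at most $e^{-2N}$. There are at most $4^N$ choices of $(X,Y)$. With the stated probability, the digraph on the blocks therefore has an arc from every such $X$ to every such $Y$.

As in \cite{BKS}, run a depth-first search on this digraph, and stop when there are as many finished blocks as unvisited ones. No arc leads from the former to the latter, so each group has fewer than $\gamma N$ blocks. The remaining blocks form the stack, which is a directed path.
\end{proof}

\begin{lemma}\label{lm:exact}
Fix $\delta,\beta,C>0$ and an integer $J\ge1$. Let $w:=\lfloor\delta n\rfloor$ and $L\ge4w$. Consider a path $v_1,\dots,v_{L+3w}$ and at least $\beta n$ other vertices, called connectors. Let at most $Cn$ half-edges be paired uniformly. Assume that each connector carries at least two of them, and that among any $J$ consecutive vertices of the path, some vertex carries one. Then the path and the new edges contain a cycle of length exactly $L$, with probability tending to $1$ uniformly in these data.
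\end{lemma}

\begin{proof}
Call an index $i$ \emph{active} if $v_i$ carries a half-edge, and select one such half-edge. Call $i$ \emph{fresh} as long as the partner of that half-edge has not been revealed.

First reveal, one at a time, the partners of $\lfloor\sqrt n\rfloor$ fresh indices $i\le w$. If the partner belongs to an index $j\in[L+2w,L+3w]$, we obtain a cycle of length $L+t$ with $w<t\le3w$. This cycle contains $v_w,\dots,v_{L+2w}$. At each step, at least $w/J-O(\sqrt n)$ choices of $j$ give a value of $t$ not seen before, so this happens with probability bounded below. W.h.p.\ we thus obtain a set $T$ of $\lceil n^{1/3}\rceil$ distinct values of $t$.

Now consider the pairs $(i,t)$ with $i\in(w,2w]$ active and $t\in T$. Let $r(i,t)\in\{0,\dots,J-1\}$ be the least $r$ for which $j:=i+t+1+r$ is active. Note that $j\le L+2w$ for large $n$. A route from $v_i$ to $v_j$ through exactly $r$ connectors replaces $t+r$ vertices by $r$. It therefore turns the cycle of length $L+t$ into one of length $L$.

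Call $(i,t)$ fresh if $i$ and $j$ are. There are at least $(w/J-1)|T|$ pairs, and each index is involved, as $i$ or as $j$, in at most $(J+1)|T|$ of them. So there is a constant $c>0$ with the following property. As long as at most $cn$ half-edges have been used, half of the pairs are fresh and half of the connectors are untouched. In that situation we can find $i$ and $r$ such that at least $|T|/(2J)$ fresh pairs $(i,t)$ have $r(i,t)=r$. Their indices $j$ are distinct.

Make the following attempt. Reveal the partner of the half-edge at $v_i$. If it lies on an untouched connector, continue from a second half-edge of that connector, and so on, through $r$ connectors. The attempt succeeds if the last partner belongs to one of the indices $j$ above. Given the past, this has probability at least $c'|T|/n$ for a constant $c'>0$. An attempt uses at most $2J$ half-edges, so we can make a number of attempts of order $n$. They all fail with probability $e^{-\Omega(|T|)}$.
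\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
Theorem~\ref{th:2} applies in probability to $\mathbb G_n$, by passing to almost surely convergent subsequences. It gives, for each $u>0$,
\[
\tfrac1n\log N_{L_n}(\mathbb G_n)\le\varphi(u)-\lambda\log u+o_{\PP}(1).
\]
This is the required upper bound. If $\lambda>\ell_*$, then $\varphi(u)-\lambda\log u<0$ for some $u>1$, and Theorem~\ref{th:2} then excludes all cycles of length at least $\lambda n$.

For the lower bound we work in the pairing model, counting cycles as sets of edges. Let $C$ be a constant such that there are at most $Cn$ half-edges. Fix $\lambda\in(0,\ell_*)$ and a small $\delta>0$ with $5\delta<\lambda$ and $\lambda+7\delta<\ell_*$. Choose $u$ with
\[
\ell(u)=\lambda+6\delta .
\]
As $\delta\to0$, this $u$ stays in a compact subset of $(0,\infty)$. Three further sets of parameters will be chosen in this order: $(\eta,\Delta)$, then $b$, then $\eps$.

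\emph{Step 1: hiding vertices.} Fix $d\ge3$ with $\pi_d>0$, a small $\eta>0$ and a large $\Delta\ge d$. Colour an edge grey if one of its ends has degree greater than $\Delta$. Colour every other edge independently: red with probability $\eta$, blue with probability $\eta$, and black otherwise. Half-edges inherit the colour of their edge. Given the colours of all half-edges, the black, red and blue half-edges are paired uniformly and independently. We condition on these colours.

Among the vertices of degree $d$, call \emph{red} those with two black half-edges and all others red. Define \emph{blue} vertices likewise, and call \emph{connectors} those with only blue half-edges. By local convergence, the numbers of these three kinds of vertices, divided by $n$, converge in probability to positive constants.

Let $G'$ be the black multigraph with the red and blue vertices suppressed. Suppressing a vertex means merging its two black edges into one, or deleting them if they form a loop, and leaving the vertex isolated. Then $G'$ is a pairing model on the remaining black half-edges. Its degree distribution converges in probability to a law $\pi'$ supported on $\{0,\dots,\Delta\}$. As $\eta\to0$ and $\Delta\to\infty$, the law $\pi'$ tends to $\pi$, with convergence of the means.

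Given $G'$, the black multigraph is recovered by reinserting the hidden vertices one at a time. If there are currently $M$ edges, the next vertex subdivides each of them with probability $2/(2M+1)$, and otherwise forms a loop. This is a P\'olya urn. So the number of red vertices that land on $j$ fixed edges of $G'$ is beta-binomial. As $n\to\infty$, it converges in law to a sum of $j$ i.i.d.\ geometric variables, whose mean $\alpha_{\rm r}>0$ is the limiting ratio of red vertices to edges of $G'$. The same holds for blue vertices, with a mean $\alpha_{\rm b}>0$.

By Propositions~\ref{pr:stab} and~\ref{pr:free}, we can fix $\eta,\Delta$ so that, for all small enough $\eps$,
\[
|\ell(\pi',u,\eps)-\ell(u)|<\delta/2,\qquad|\varphi(\pi',u,\eps)-\varphi(u)|<\delta .
\]
We also require that $\alpha_{\rm r}+\alpha_{\rm b}<1$, and that w.h.p.\ at most $\delta n$ edges are red, blue, or incident to a hidden vertex.

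\emph{Step 2: many systems of long paths.} Let $b$ be a large integer, to be fixed in Step~3. Ignore the loops and multiple edges of $G'$. Let $\mathcal H$ be the set of subgraphs $H$ of $G'$ of maximum degree at most $2$ with
\[
(\lambda+5\delta)n\le|H|\le(\lambda+7\delta)n,\qquad\tips(H)\le n/b^2 .
\]
The subgraphs with more than $n/b^2$ tips have total weight at most $(1+u)^{Cn}\eps^{n/b^2}$. This is at most $e^{-n}$ if $\eps$ is small enough. By Proposition~\ref{pr:local}, w.h.p.\ $\mathcal H$ then carries at least half of $Z_{G'}(u,\eps)$. Each of its elements has weight at most $u^{|H|}$. Hence w.h.p.\ $\mathcal H$ is nonempty and
\begin{equation}\label{eq:many}
\tfrac1n\log|\mathcal H|\ge\varphi(u)-\ell(u)\log u-2\delta-\delta|\log u|
=\sigma(\lambda+6\delta)-O(\delta).
\end{equation}
We now condition on $G'$ as well.

\emph{Step 3: one long path.} Fix $H\in\mathcal H$. Since $G'$ has $o(n)$ cycles of any bounded length, $H$ has at most $n/b^2$ nontrivial components when $n$ is large. So $H$ contains at least $(|H|-n/b)/(b+1)$ vertex-disjoint paths with $b$ edges each. Call them \emph{pieces}, and orient them. Let $a:=\lfloor b^{2/3}\rfloor$ and $k:=\lfloor\alpha_{\rm r}a/2\rfloor$.

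Reinsert the hidden vertices. Call a piece \emph{good} if the following hold:
\begin{itemize}
\item its first $a$ edges receive at least $k$ red vertices, and so do its last $a$ edges;
\item its other edges receive at least one blue vertex;
\item it receives at most $b$ vertices in total.
\end{itemize}
Let $\gamma:=\delta/10$. By Step~1 and the law of large numbers, if $b$ and then $n$ are large, each piece is good with probability at least $1-\gamma\delta$. By Markov's inequality, with probability at least $1-\delta$, a fraction at least $1-\gamma$ of the pieces are good.

In each good piece, take as entries $k$ red half-edges on its first $a$ edges, and as exits $k$ red half-edges on its last $a$ edges. The number $N$ of good pieces is at least $\lambda n/(2b)$. Thus $Nk^2/n$ is at least of order $b^{1/3}$, and Lemma~\ref{lm:merge} applies when $b$ is large. W.h.p.\ it yields a path which runs through the middle parts of at least $(1-2\gamma)N$ good pieces. For large $b$, the length of this path is at least
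\[
(1-3\gamma)\,\frac{b-2a}{b+1}\,\big(|H|-n/b\big)\ge(\lambda+4\delta)n .
\]
Each piece on the path contributes at most $2b+1$ vertices, one of which is blue. So any $J:=4b+2$ consecutive vertices include a blue one. The connectors are not on the path, since they have no black or red half-edge.

\emph{Step 4: closing and counting.} The blue pairing has not been revealed yet. By Lemma~\ref{lm:exact}, w.h.p.\ it produces a cycle $\Gamma(H)$ of length exactly $L_n$, made of edges of the path and blue edges. In summary, for each $H\in\mathcal H$ the construction succeeds with probability at least $1-\delta-o(1)$, uniformly in $H$. By Markov's inequality, with probability at least $1-2\delta-o(1)$ it succeeds for at least half of $\mathcal H$.

All but at most $\delta n$ edges of $\Gamma(H)$ are unsubdivided edges of $G'$, and these belong to $H$. So $\Gamma(H)$ determines all but at most $9\delta n$ edges of $H$. A given cycle therefore arises from at most $\sum_{i\le9\delta n}\binom{\lceil Cn\rceil}{i}=e^{O(\delta\log(1/\delta))n}$ elements of $\mathcal H$. Together with \eqref{eq:many}, this shows that with probability at least $1-2\delta-o(1)$,
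\[
N_{L_n}\ge1\qquad\text{and}\qquad\tfrac1n\log N_{L_n}\ge\sigma(\lambda+6\delta)-O\big(\delta\log(1/\delta)\big).
\]
Letting $\delta\to0$ proves the lower bound, since $\sigma$ is continuous.

We have also shown that $N_{L_n}\ge1$ w.h.p., so $\sigma\ge0$ on $(0,\ell_*)$. Being strictly concave, $\sigma$ is positive there.
\end{proof}

\end{document}
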